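\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand\bF{\mathbb{F}}
\newcommand\bP{\mathbb{P}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fp{\mathfrak{p}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Card{\sharp}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Aut{Aut}
\newcommand\case[1]{\textup{(}\textit{#1}\textup{)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title[Curves with many points of given order]{An inverse theorem for torsion points of given order on curves embedded in their jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic curves, Jacobians, Torsion points, Finite fields}
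\subjclass[2020]{Primary 14H40, 11G20; Secondary 11G10, 14G17}

\begin{document}

\begin{abstract}
Let $X$ be a curve of genus $g\geq 2$ over an algebraically closed field of any characteristic, embedded in its jacobian. We show that if $X$ contains more than a constant times $N^{1+1/g}$ points of order dividing $N$, then all but that many of them are rational over one finite field, and we obtain an asymptotic formula for their number. The constant depends only on $g$. The exponent actually obtained is optimal for $g\leq 4$, and in every genus its excess over $1$ is optimal up to a factor $2$. As an application, when $N$ is large a curve with $\gg N^2$ such points has jacobian isogenous to a power of an elliptic curve, and the number of points is asymptotic to $N^2/m$ for an integer $m$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field, $p\geq 0$ is its characteristic, and $X$ is a smooth projective connected curve over $k$ of genus $g\geq 2$. A base point $\infty$ identifies $X$ with a subvariety of its jacobian $J$. For $N\geq 1$ we write $J[N]$ for the kernel of $N$ on $J(k)$, and we put $X[N]=X\cap J[N]$.

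Boxall proved that $\Card X[N]=O(gN^2)$ \cite{Bo20}. Using wronskians, he then showed that for $N\geq 2g-1$
\begin{equation*}
\Card X[N]\leq (3-\tfrac1g)N^2+(8-\tfrac1g)N+4g
\end{equation*}
unless a certain multiple of $X$ lies in the negative of the theta divisor \cite{Bo22}. For $g=2$ over the complex numbers, Pareschi \cite{Pa21} obtained the bound $\frac32N^2$. The problem belongs essentially to finite fields: the total number of torsion points is bounded in terms of $g$ in characteristic zero (K\"uhne \cite{Ku21}) and for non-isotrivial curves over function fields (Looper, Silberman and Wilms \cite{LSW21}). Over finite fields, quadratic growth does occur. As noted in \cite{Bo22}, if the Frobenius endomorphism over $\bF_q$ is multiplication by $1-N$, then $X[N]=X(\bF_q)$ has $N^2+2(g-1)(N-1)$ elements.

One would like to know which curves have many points of order dividing $N$, and how many they have. We show that, almost down to the square root of the general bound, rational points over a finite field are the only source. Put
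\begin{equation*}
d=\Big\lfloor\frac g2\Big\rfloor,\qquad \theta=1+\frac1{2d+1}\leq 1+\frac1g.
\end{equation*}

\begin{theorem}\label{theo:main}
There is a constant $C$, depending only on $g$, such that for all $k$, $X$, $\infty$ and $N$, \emph{either}
\begin{equation*}
\Card X[N]\leq CN^{\theta}
\end{equation*}
\emph{or} $p>0$ and $X$ has a model over a finite field $\bF_q\subseteq k$, with $q\leq CN^{2\theta}$, for which
\begin{equation*}
\Card\big(X[N]-X(\bF_q)\big)\leq CN^\theta\qquad\text{and}\qquad \Big|\Card X[N]-\frac qc\Big|\leq CN^\theta.
\end{equation*}
Here $c$ is the index of $J[N]\cap J(\bF_q)$ in $J(\bF_q)$.
\end{theorem}

Nothing is assumed about $p$, which may be small and may divide $N$, or about $J$. The existence of a model over a finite field is part of the conclusion. The exponent cannot be improved by much.

\begin{prop}\label{prop:sharp}
Theorem~\ref{theo:main} becomes false if $\theta$ is replaced by a number less than $\frac43$ when $g=2$, or less than $1+\frac1{2g-3}$ when $g\geq3$. In particular $\theta$ is optimal for $g=2$, $3$ and $4$.
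\end{prop}

The Theorem describes the curves for which quadratic growth occurs.

\begin{cor}\label{cor:quadratic}
Let $\eps>0$. If $N$ is sufficiently large in terms of $g$ and $\eps$, and $\Card X[N]\geq\eps N^2$, then $J$ is isogenous to a power of an elliptic curve, and there is an integer $m\geq1$ such that
\begin{equation*}
\Card X[N]=\frac{N^2}{m}+O_g(N^\theta).
\end{equation*}
\end{cor}

\begin{cor}\label{cor:fixed}
Fix $X$, and suppose that $J$ is not supersingular. Then $\Card X[N]=O_X(N^\theta)$.
\end{cor}

The closest earlier results concern tori. For a subgroup $G$ of $\bF_p^\times$ that is small compared with $p$, Garcia and Voloch \cite{GV88} showed that $x+y=1$ has $O((\Card G)^{2/3})$ solutions in $G$. Heath-Brown and Konyagin \cite{HK00} obtained this by Stepanov's method, and Vyugin and Shkredov \cite{VS12} reached exponents tending to $\frac12$ for certain lines in tori of large dimension. Corvaja and Zannier \cite{CZ13} treated arbitrary curves in two-dimensional tori. Their bound, like Lewko's recent Szemer\'edi--Trotter theorem \cite{Le26}, contains a term proportional to $1/p$ and gives no power saving for fixed $p$. For complex abelian varieties, Dolce and Zucconi \cite{DZ26} prove an inequality with exponent $\frac23$ in the degree, which corresponds to $N^{4/3}$ here.

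Our auxiliary functions (\S~\ref{sec:aux}) are the abelian counterparts of those in \cite{HK00,VS12}. The difference is that in small characteristic they may vanish identically on $X$, and we have to find out why. The functions that vanish cut out a formal subscheme of $J$ of dimension at most $d$, which is swept out by translates of $-X$. In \S~\ref{sec:germs} we show that the translates through a point vary independently. The geometry is reminiscent of the translation manifolds of Lie and Wirtinger (see \cite{Li83}). In \S~\ref{sec:frob} we deduce that each translate comes from a map of $X$ to itself, and that these maps fix most of $X[N]$. This step alternates differentiation with Frobenius descent, as in the work of Abramovich and Voloch \cite{AV92} on the Mordell--Lang conjecture. Weil's theorem completes the proof in \S~\ref{sec:count}. The Corollaries and Proposition~\ref{prop:sharp} are proved in \S~\ref{sec:applex}.

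Because we use an ultraproduct, $C$ is not explicit. We therefore do not address the dependence on $g$, which is also studied in \cite{Bo22}. Nor do we determine the best exponent when $g\geq5$. Implied constants depend only on $g$ unless stated otherwise.

\section{Formal subschemes swept out by translates of a curve}\label{sec:germs}

Let $\ft$ be the Lie algebra of $J$, and let $\hat J$ be its formal group, with coordinates $w=(w_1,\dots,w_g)$. Sums and differences of points always refer to the group law.

Let $y$ be a point of $X$ with values in a local $k$-algebra $O$. Choose an \'etale coordinate $h$ near $y$, and let $y(t)\in X(O[[t]])$ be defined by $y(0)=y$ and $h(y(t))=h(y)+t$. Let $\omega(y)\in\ft\otimes O$ be the derivative of $y(t)-y$ at $t=0$. The choice of $h$ will not matter. Projectively, $\omega$ is the canonical map. Hence a point $y$ with values in a field, and not defined over $k$, has $\omega(y)$ in no proper subspace defined over $k$. We call $y_1,\dots,y_r$ \emph{independent} if $(y_1,\dots,y_r)$ is a generic point of $X^r$ over $k$.

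Suppose that $\hat J$ acts on a $k$-algebra $\cA$. By this we mean that there is a $k$-algebra homomorphism $\cA\to\cA[[w]]$, $\Phi\mapsto\Phi^w$, with $\Phi^0=\Phi$ and $\Phi^{w+w'}=(\Phi^{w'})^w$. Let $\Phi\mapsto\bar\Phi$ be a $k$-algebra homomorphism from $\cA$ to a field $F$ generated by its image. Write $\bar\Phi^w\in F[[w]]$ for the image of $\Phi^w$. The series $\bar\Phi^w$ with $\bar\Phi=0$ define a formal subscheme $V\subseteq\hat J_F$, which we call the \emph{germ} of these data.

Let $O$ be a complete noetherian local $F$-algebra and let $v\in V(O)$. The map $\Phi\mapsto\bar\Phi^v$ induces a $k$-algebra homomorphism $\tau_v:F\to O$, congruent to the structure map modulo the maximal ideal, and
\begin{equation}\label{eq:homog}
\bar\Phi^{v+w}=\tau_v(\bar\Phi^w).
\end{equation}
Let $T\subseteq\ft\otimes F$ be the Zariski tangent space of $V$ at $0$, and let $\delta=\dim T$. By \eqref{eq:homog}, the tangent space $T_v\subseteq\ft\otimes O$ at $v$ is the base change of $T$ by $\tau_v$, so it is free of rank $\delta$. \emph{In this section we assume $\delta\leq g/2$.}

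Let $X'$ be a second curve of genus $g$ over $k$, with jacobian $J'$, and let $\psi:\hat J'\to\hat J$ be a homomorphism over $k$. The condition $\psi(y(t)-y)\in V$ defines a closed subscheme $E_\psi$ of $X'_F$. By \eqref{eq:homog}, for $v\in V(O)$ and $y\in X'(O)$,
\begin{equation}\label{eq:E}
y\in\tau_v^*E_\psi\quad\Longleftrightarrow\quad v+\psi(y(t)-y)\in V(O[[t]]).
\end{equation}

\begin{lemma}\label{lem:move}
Suppose that the image of $\mathrm d\psi$ is not contained in $T$.

\case{i} The scheme $E_\psi$ is finite.

\case{ii} Let $y\in E_\psi(\bar F)$ and $v=\psi(y(t)-y)$. Let $z_1,z_2\in X(\bar F[[t]])$ be distinct points, non-constant in $t$, with $\omega(z_1),\omega(z_2)\in T_v$. Then there is a separable map $\phi:X_{\bar F}\to Z$ of degree $2$ or $3$ to a smooth curve such that $(z_1,z_2)$ lies on a component $Y$ of $X\times_ZX$ other than the diagonal. The curve $Y\subseteq X\times X$ is defined over $k$.
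\end{lemma}

\begin{proof}
\case{i} If $y\in E_\psi$ then $\mathrm d\psi(\omega(y))\in T$. This cannot hold for all $y$.

\case{ii} We first find a subspace $T'\subseteq\ft\otimes\bar F$, independent of $t$ and of dimension $\delta-1$, that is contained in $T_v$. Let $\epsilon^2=0$, and consider the pairs $(u,c)\in T_{\bar F}\times\bar F$ such that $y(c\epsilon)\in\tau_{\epsilon u}^*E_\psi$. Since $E_\psi$ is a divisor, this is one linear condition, so the pairs form a space of dimension at least $\delta$. For such a pair, apply \eqref{eq:E} and replace $t$ by $t-c\epsilon$. This gives
\begin{equation*}
v+\epsilon\big(u-c\,\mathrm d\psi(\omega(y))\big)\in V.
\end{equation*}
Thus the linear map $(u,c)\mapsto u-c\,\mathrm d\psi(\omega(y))$ takes values in $T_v$. Its kernel has dimension at most $1$, so $T'$ exists.

Project the canonical image of $X$ from $T'$. We obtain a curve that spans $\bP^{g-\delta}$, and so has degree at least $g-\delta$. Let $Z$ be its normalization and $\phi:X_{\bar F}\to Z$ the induced map. Then
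\begin{equation*}
(g-\delta)\deg\phi\leq2g-2.
\end{equation*}
Hence $\deg\phi\leq3$, with equality only if $g\geq4$. Over $\bar F((t))$, both $\omega(z_1)$ and $\omega(z_2)$ span the line $T_v/T'$, so $\phi(z_1)=\phi(z_2)$. Therefore $\phi$ is separable of degree $2$ or $3$.

If $\phi$ is Galois, then $Y$ is the graph of an automorphism of $X$, and is defined over $k$. Otherwise $\deg\phi=3$ and $X\times_ZX=\Delta+Y$, where $\Delta$ is the diagonal. Let $g'$ be the genus of $Z$. From $(\Delta+Y)^2=9(2-2g')$ and $(\Delta+Y)\cdot\Delta=3(2-2g')$ we get $Y^2=8-2g-6g'$. If this is negative, then $Y$ is an isolated point of the Hilbert scheme, and so is defined over $k$. In the remaining case $g=4$ and $Z=\bP^1$. Then $X$ is not hyperelliptic and has at most two pencils of degree $3$, which are therefore defined over $k$.
\end{proof}

Now take $X'=X$ and $\psi=-1$, and write $E=E_{-1}$. This scheme is finite because $\delta<g$.

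\begin{prop}\label{prop:indep}
Let $y_1,\dots,y_r$ be distinct points of $E(\bar F)$, none defined over $k$. Then they are separable over $F$ and independent, and $r\leq\delta$.
\end{prop}

\begin{proof}
\case{a} \emph{The scheme $E$ is \'etale over $F$.} Suppose it is not \'etale at $y$, and put $v=y-y(t)$. By \eqref{eq:E}, $y(t)\in\tau_v^*E$. The resulting morphism from the spectrum of the domain $\bar F[[t]]$ to the finite scheme $E$ factors through the closed point under $y$. The derivative of a local equation of $E$ vanishes at that point, so $y(t+\epsilon)\in\tau_v^*E$. By \eqref{eq:E} again,
\begin{equation*}
v+y(t+\epsilon)-y(t+\epsilon+s)\in V.
\end{equation*}
Taking $s=-t-\epsilon$ gives $\omega(y(t))\in T\otimes_F\bar F[[t]]$. This is impossible, since $y(t)$ is not defined over $\bar F$ and $\delta<g$.

Let $O$ be a power series ring over $\bar F$ and let $u\in V(O)$. By Hensel's lemma, $\tau_u$ has a unique extension to the separable closure of $F$ that is congruent to the inclusion. Put $y_i^u=\tau_u(y_i)$. This is the only point of $\tau_u^*E$ reducing to $y_i$. Hence \eqref{eq:E} shows that $\omega(y_i^u)\in T_u$ and that, for any $z\in X(O)$ reducing to $y_i$,
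\begin{equation}\label{eq:flow}
u'=u+y_i^u-z\in V(O)\qquad\text{and}\qquad y_i^{u'}=z.
\end{equation}

\case{b} \emph{If $v=y_1-y_1(t)$, then $y_j^v=y_j$ for all $j\neq1$.} We have $y_1^v=y_1(t)$. Suppose that $z(t)=y_j^v$ is not constant. Lemma~\ref{lem:move} gives $\phi$ and $Y$ with $(y_1(t),z(t))\in Y$. Then $(y_1,y_j)\in Y$, and as $Y$ is defined over $k$ we have $(y_1^u,y_j^u)\in Y$ for every $u$. Both projections of $Y$ are \'etale at its generic point $(y_1,y_j)$, so each of $y_1^u$ and $y_j^u$ determines the other. Put
\begin{equation*}
c(t)=(y_1-y_1(t))+(z(t)-y_j).
\end{equation*}
Suppose $u\in V$ satisfies $y_1^u=y_1$. Applying \eqref{eq:flow} first with $i=1$ and then with $i=j$ shows that $u+c(t)$ lies in $V$ and has the same property. Hence
\begin{equation}\label{eq:sums}
c(t_1)+\dots+c(t_n)\in V\qquad\text{for all $n$.}
\end{equation}

The map $(a,b)\mapsto(b-a)-(y_j-y_1)$ sends $Y$ to a curve through $0$ in $J$. Let $B$ be the abelian subvariety it generates, which is defined over $k$. We claim that $\hat B\subseteq V$. Choose $n$ such that the sum map $Y^n\to B$ is surjective, and let $f$ be one of the equations of $V$. Over the fraction field of $\bar F[[t_1,\dots,t_n]]$, the point $(y_1(t_i),z(t_i))_i$ is generic in $Y^n$. The sum map is flat there, and so is injective on completed local rings. By \eqref{eq:sums}, $f(\sum c(t_i+s_i))=0$. It follows that $f(\sum c(t_i)+w)$ vanishes for $w\in\hat B$. Putting all $t_i=0$ proves the claim.

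Next let $\rho:X\to J/B$ be the projection. Then $\rho(b)-\rho(a)$ is constant on $Y$. Since $Y$ is either symmetric or the graph of an automorphism of order $3$, this constant is killed by $6$. Thus $6\rho$ is constant on the fibres of $\phi$, and factors through $Z$. The Hurwitz formula now gives $\dim J/B\leq(g+1)/2$.

Finally, $T_{\bar F}$ contains the Lie algebra of $B$, which is therefore a proper subspace defined over $k$. It also contains $\omega(y_1)$, which lies outside that subspace. So $\delta\geq\dim B+1>g/2$, a contradiction.

\case{c} By \case{b}, $\tau_v$ fixes $k(y_2,\dots,y_r)$. Being congruent to the identity, it also fixes any element algebraic over this field. Since it moves $y_1$, this point is transcendental over the others. The same applies to each $y_i$, so the points are independent. The vectors $\omega(y_i)\in T_{\bar F}$ then span a space of dimension $\min(r,g)$, whence $r\leq\delta$.
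\end{proof}

We need a second application of Lemma~\ref{lem:move}. Let $W_r\subseteq J$ be the image of $X^r$ under the sum map.

\begin{prop}\label{prop:Wr}
Let $y_1,\dots,y_r$ be independent points of $X$ with values in an algebraically closed extension of $k$, where $r\leq g/2$, and let $e=\sum y_i$. Let $\psi:\hat J'\to\hat J$ satisfy $\mathrm d\psi\neq0$. Let $\eta$ be a point of $X'$ with values in the same field, not defined over $k$, such that
\begin{equation*}
e+\psi(\eta(t)-\eta)\in W_r.
\end{equation*}
Then $\mathrm d\psi(\omega(\eta))$ is a non-zero multiple of one of the $\omega(y_i)$.
\end{prop}

\begin{proof}
Take for $\cA$ the local ring of $J$ at the generic point of $W_r$, with $\hat J$ acting by translation, and put $\bar\Phi=\Phi(e)$. The germ is $V=\{v\mid e+v\in W_r\}$. The map $X^r\to W_r$ is generically \'etale, so the $\omega(y_i)$ form a basis of $T_{\bar F}$. Their span contains no non-zero vector $u\in\ft$, because $r\leq g-1$ independent points give linearly independent vectors modulo $u$. So Lemma~\ref{lem:move} applies, and $\eta\in E_\psi(\bar F)$.

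Let $v=\psi(\eta(t)-\eta)$, and write $e+v=\sum z_i$ with $z_i\in X(\bar F[[t]])$ reducing to $y_i$. Then $\omega(z_i)\in T_v$. If two of these points $z_i$, $z_j$ were non-constant, $(y_i,y_j)$ would lie on a curve defined over $k$. Hence at most one is non-constant. Differentiating at $t=0$ gives the result, since $\mathrm d\psi(\omega(\eta))\neq0$.
\end{proof}

\section{The auxiliary functions}\label{sec:aux}

Fix $X$ and $N$, let $K=k(X)$, and put
\begin{equation*}
\ell=\lceil N^{2/(2d+1)}\rceil,\qquad M=\ell^{d+1}.
\end{equation*}
Then $M\asymp N^\theta$ and $\ell N^2\leq M^2$.

Let $\alpha:J\to A=J/J[N]$ be the quotient by the group of $k$-points $J[N]$. It is \'etale, even when $p$ divides $N$. Multiplication by $N$ factors as $\nu\circ\alpha$ with $\nu$ an isogeny. If $\Theta$ is a theta divisor, then $3\nu^*\Theta$ is very ample. Choose $D\in|3\nu^*\Theta|$ not containing $0$, and let $\cP_b=\alpha^*H^0(A,bD)\subseteq k(J)$. The functions in $\cP_b$ are regular at $0$ and invariant under $J[N]$. Their restrictions to $X$ have poles bounded by one divisor, of degree $3gN^2b$. The differentials of the functions in $\cP_1$ span the cotangent space of $J$ at the generic point of $X$.

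A function $\Phi(x,z)$ on $X\times J$ is \emph{of type $(a,b)$} if it lies in $H^0(X,\fa)\otimes\cP_b$ for some effective divisor $\fa$ of degree at most $a$. We attach to it the functions
\begin{equation*}
\bar\Phi(x)=\Phi(x,x)\quad\text{on $X$},\qquad \tilde\Phi(x,y)=\Phi(x,x-y)\quad\text{on $X\times X$}.
\end{equation*}
Let $\mu(\Phi)$ be the order of vanishing, possibly infinite, of $\tilde\Phi$ along $\Delta$. When it is finite, the leading term of $\tilde\Phi$ along $\Delta$ is a non-zero section of $\Omega_X^{\otimes\mu(\Phi)}(\fa)$.

\begin{lemma}\label{lem:orders}
Let $\Phi$ be of type $(a,b)$.

\case{i} The function $\bar\Phi$ has at most $a+3gN^2b$ poles, counted with multiplicity.

\case{ii} If $\xi\in X[N]$, then $\tilde\Phi(x,\xi)=\bar\Phi(x)$. If moreover $\xi\notin\fa$, then $\ord_\xi\bar\Phi\geq\mu(\Phi)$.

\case{iii} If $\mu(\Phi)$ is finite, then $\ord_\xi\bar\Phi=\mu(\Phi)$ for all but at most $2a+2g\mu(\Phi)$ points $\xi\in X[N]$.
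\end{lemma}

\begin{proof}
Part \case{i} is clear, and \case{ii} follows from invariance under $J[N]$. Equality holds in \case{ii} unless $\xi$ is a zero of the leading term, which gives \case{iii}.
\end{proof}

\begin{lemma}\label{lem:stepanov}
There is a constant $C_1=C_1(g)$ with the following property. Suppose $\Card X[N]>C_1M$, and let $T_1\subseteq\ft\otimes K$ be a subspace of dimension $d+1$. Then there is a function $\Phi$ of type $(5gM,7g(d+1)\ell)$ such that $\bar\Phi=0$ and the differential of $\Phi$ with respect to $z$, taken at $z=x$, does not vanish on $T_1$.
\end{lemma}

\begin{proof}
Choose $u_0,\dots,u_d\in\cP_1$ whose differentials at $z=x$ are linearly independent on $T_1$. Let $\omega_0\neq0$ be a regular differential on $X$. Put $a_0=M+2g+1$, $\fa=a_0[\infty]+\operatorname{div}\omega_0$ and $U=H^0(X,\fa)$. Then $\dim U\geq M$ and $\deg\fa=M+4g-1$.

Consider the polynomials $\Psi(Z_0,\dots,Z_d)$ with coefficients in $U$ and degree less than $7g\ell$ in each variable. They form a space of dimension at least $(7g)^{d+1}M^2$. The requirement $\mu(\Psi(u_0,\dots,u_d))\geq M$ imposes at most
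\begin{equation*}
\sum_{j=0}^{M-1}\big(\deg\fa+(2g-2)j+1\big)\leq7gM^2
\end{equation*}
linear conditions, so some $\Psi\neq0$ satisfies it. By Lemma~\ref{lem:orders}, $\Psi(\bar u_0,\dots,\bar u_d)$ has $O(M^2)$ poles and at least $M(C_1M-\deg\fa)$ zeros. It therefore vanishes if $C_1$ is large.

Now take a non-zero $\Psi$ of least total degree, with coefficients in $U$, such that $\Psi(\bar u)=0$. Suppose all its partial derivatives are zero. Then $p>0$ and $\Psi=\sum_ic_iZ^{pi}$. Let $\kappa(h)=\mathcal C(h\omega_0)/\omega_0$, where $\mathcal C$ is the Cartier operator. Choose $s\in K$ whose only pole is at $\infty$, of order $2g$ or $2g+1$ and prime to $p$. For $0\leq j<p$, the differential $s^jc_i\omega_0$ has its only possible pole at $\infty$, of order at most $pa_0$. Hence $\kappa(s^jc_i)\in U$. The $s^j$ form a basis of $K$ over $K^p$, so for some $j$ the polynomial $\sum_i\kappa(s^jc_i)Z^i$ is non-zero. Its value at $\bar u$ is $\kappa(s^j\Psi(\bar u))=0$, contradicting minimality.

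So some partial derivative of $\Psi$ is non-zero, and by minimality it does not vanish at $\bar u$. The function $\Phi=\Psi(u_0,\dots,u_d)$ has the required properties.
\end{proof}

\section{Construction of self-maps of $X$}\label{sec:frob}

The following Proposition is the main step in the proof of Theorem~\ref{theo:main}.

\begin{prop}\label{prop:maps}
There is a constant $C_2=C_2(g)$ such that, for all $X$ and $N$, one can find at most $d$ non-constant morphisms $\pi_i:X\to X$ with the following properties. Each $\pi_i$ is different from the identity and has degree at most $C_2M^2$, and all but at most $C_2M$ points of $X[N]$ are fixed by some $\pi_i$.
\end{prop}

Suppose this is false. For each $n\geq1$, choose a counterexample $(k_n,X_n,\infty_n,N_n)$ with $C_2=n$. In particular,
\begin{equation}\label{eq:many}
\Card X_n[N_n]>nM_n.
\end{equation}
Fix a non-principal ultrafilter. In this section, statements about sequences are understood to hold for a set of $n$ in the ultrafilter. Implied constants may depend on the sequences, but not on $n$.

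Let $k$, $K$ and $L$ be the ultraproducts of the fields $k_n$, of the fields $K_n=k_n(X_n)$, and of the perfect closures of the $K_n$. Then $k$ is algebraically closed and $L$ is perfect. Pointed curves of genus $g$ and their jacobians are parametrized by a scheme of finite type over $\bZ$. So the $X_n$ define a curve $X$ of genus $g$ over $k$, with jacobian $J$. Points of $X$ or $J$ with values in an ultraproduct are represented by sequences of points, and similarly for functions. We represent local coordinates $w$ of $J$ at $0$ by local coordinates on the $J_n$. Note that $K$ contains $k(X)$, but is much larger.

Let $\cA$ be the ring of classes of sequences $\Phi=(\Phi_n)$, with $\Phi_n$ of type $(O(M_n),O(\ell_n))$. If $u\in\cP_b$, the coefficient of $w^i$ in $u(z+w)$ lies in $\cP_{b+|i|}$. Hence $\hat J$ acts on $\cA$ by translation in $z$. Let $F\subseteq K$ be the field generated by the $\bar\Phi$, and let $V$ be the corresponding germ.

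\begin{lemma}
We have $\delta\leq d$.
\end{lemma}

\begin{proof}
Otherwise $T\otimes_FK$ has a subspace of dimension $d+1$, represented by subspaces of $\ft_n\otimes K_n$. By \eqref{eq:many} and Lemma~\ref{lem:stepanov}, there is then an equation of $V$ whose linear part does not vanish on $T$. This is absurd.
\end{proof}

Next we find a point of $E$. By \eqref{eq:many} and Lemma~\ref{lem:orders}, for $\Phi\in\cA$ we have
\begin{equation}\label{eq:kernel}
\bar\Phi=0\quad\Longleftrightarrow\quad\mu(\Phi_n)\geq M_n\quad\Longleftrightarrow\quad\mu(\Phi_n)\text{ is not }O(M_n).
\end{equation}
Indeed, if $\mu(\Phi_n)\geq M_n$ then $\bar\Phi_n$ has more zeros than poles, while if $\mu(\Phi_n)=O(M_n)$ then $\bar\Phi_n$ has finite order at some point.

Let $\cO$ be the ultraproduct of the local rings of $X_n\times X_n$ at the generic point of the diagonal. The elements whose order along the diagonal is not $O(M_n)$ form a prime ideal $\fp$. Let $\Lambda$ be the fraction field of $\cO/\fp$. By \eqref{eq:kernel}, $\bar\Phi\mapsto\tilde\Phi$ defines an embedding $F\to\Lambda$. The two projections define points $x,y\in X(\Lambda)$. They are not defined over $k$. They are distinct, because $h(x)-h(y)$ has order $1$ for a separating function $h$.

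Suppose $\bar\Phi=0$. The value of $\bar\Phi^w$ at $w=y-y(t)$, computed in $\Lambda[[t]]$, is $\tilde\Phi(x,y(t))$. The coefficient of $t^j$ here is a Hasse derivative of $\tilde\Phi$. It has order at least $\mu(\Phi_n)-j$ along the diagonal, so it lies in $\fp$. Hence $y\in E(\Lambda)$.

In particular $y$ is algebraic over $F$. Let $y_1,\dots,y_r\in X(\bar L)$ be its conjugates over $F$. By Proposition~\ref{prop:indep} they are separable over $F$ and independent, and $r\leq d$.

\begin{lemma}\label{lem:split}
Each $y_i$ belongs to $X(K)$.
\end{lemma}

\begin{proof}
An element of $L$ that is separable over $K$ lies in $K$, so it is enough to prove that $y_i\in X(L)$. By induction, it suffices to show that every non-empty subset of $\{y_1,\dots,y_r\}$ stable under the absolute Galois group of $L$ contains an $L$-rational point.

Let $y_1,\dots,y_s$ be such a subset. Its sum $e\in J(L)$ is represented by non-constant points $e_n$ of the varieties $W_s\subseteq J_n$, with values in the perfect closures of the $K_n$. If $k_n$ has characteristic $p_n>0$, let $K_n'$ be the smallest of the fields $K_n^{p_n^j}$, $j\in\bZ$, over which $e_n$ is rational. In characteristic $0$, let $K'_n=K_n$. Then $K'_n$ is the function field of a curve $X'_n$ of genus $g$, and $e_n$ is a morphism $X'_n\to W_s$ with non-zero differential. Up to translation, it is the restriction of a homomorphism $\psi_n:J'_n\to J_n$.

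The $X'_n$ define a curve $X'$ over $k$. Their generic points define a point $\eta\in X'(L)$, not defined over $k$. The Taylor series of the $\psi_n$ define, coefficient by coefficient, a homomorphism $\psi:\hat J'\to\hat J$ over $k$ with $\mathrm d\psi\neq0$. This requires no bound on the degrees of the $\psi_n$. We have $e+\psi(\eta(t)-\eta)\in W_s$, since this holds for each $n$ modulo every power of $t$.

By Proposition~\ref{prop:Wr}, the non-zero $L$-rational vector $\mathrm d\psi(\omega(\eta))$ is proportional to some $\omega(y_i)$ with $i\leq s$. The vectors $\omega(y_1),\dots,\omega(y_s)$ are linearly independent, so the Galois group fixes this $y_i$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:maps}]
By Lemma~\ref{lem:split}, $y_i$ is represented by non-constant morphisms $\pi_i:X_n\to X_n$. We omit the index $n$ on morphisms and functions. No $\pi_i$ is the identity. Indeed, the identity represents a point of $X(F)$ whose image in $X(\Lambda)$ is $x$, and $x\neq y$.

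Let $h\in k(X)$ be non-constant. The polynomial $\prod_i(Z-h(y_i))$ has coefficients in $F$. So there are $\Phi_0,\dots,\Phi_r\in\cA$, with $\bar\Phi_0\neq0$, such that
\begin{equation}\label{eq:minpoly}
\bar\Phi_0\prod_{i=1}^r(Z-h\circ\pi_i)=\sum_{j=0}^r\bar\Phi_jZ^{r-j}.
\end{equation}
The $\bar\Phi_j$ have degree $O(M_n^2)$. Hence so do the roots $h\circ\pi_i$, and $\deg\pi_i=O(M_n^2)$.

In $\Lambda$, the element $h(y)$ is a root of \eqref{eq:minpoly}. So $\sum_j\tilde\Phi_j(x,y)h(y)^{r-j}$ vanishes to order at least $M_n$ along the diagonal. This function is regular at $(\xi,\xi)$ for all but $O(M_n)$ points $\xi\in X_n[N_n]$. Put $y=\xi$ and use Lemma~\ref{lem:orders}~\case{ii}. We find that
\begin{equation*}
\bar\Phi_0\prod_{i=1}^r\big(h(\xi)-h\circ\pi_i\big)
\end{equation*}
has order at least $M_n$ at $\xi$. On the other hand, by \eqref{eq:kernel} and Lemma~\ref{lem:orders}~\case{iii}, $\ord_\xi\bar\Phi_0<M_n$ with $O(M_n)$ exceptions. Therefore, for all but $O(M_n)$ points $\xi\in X_n[N_n]$, there is an $i$ with $h(\pi_i\xi)=h(\xi)$.

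Write $k(X)=k(h_1,h_2)$, and apply this to $h=h_1+\lambda h_2$ for $r+1$ distinct $\lambda\in k$. For each remaining $\xi$, two values of $\lambda$ give the same $i$. Then $(h_1,h_2)$ takes the same value at $\pi_i\xi$ and at $\xi$. Outside a set of bounded size, this forces $\pi_i\xi=\xi$. For large $n$, this contradicts the choice of $X_n$ and $N_n$.
\end{proof}

\section{Counting the fixed points}\label{sec:count}

A morphism $\pi:X\to X$ of degree $q>1$ is purely inseparable, by the Hurwitz formula. By Frobenius descent it is the Frobenius morphism of a model of $X$ over $\bF_q$. We call $\pi$ a \emph{Frobenius map}. We write $G_\pi=J[N]\cap J(\bF_q)$ for this model, and $c_\pi$ for the index of $G_\pi$ in $J(\bF_q)$.

\begin{lemma}\label{lem:weil}
If $\pi$ fixes a point of $X[N]$, then it fixes $q/c_\pi+O(\sqrt q)$ of them.
\end{lemma}

\begin{proof}
Let $\xi_0$ be such a point. A point $\xi\in X(\bF_q)$ lies in $X[N]$ exactly when $\xi-\xi_0\in G_\pi$. By Weil's theorem, $|\sum_{\xi\in X(\bF_q)}\chi(\xi-\xi_0)|\leq(2g-2)\sqrt q$ for every non-trivial character $\chi$ of $J(\bF_q)$, and $\Card X(\bF_q)=q+O(\sqrt q)$. Average over the characters trivial on $G_\pi$.
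\end{proof}

The automorphisms and Frobenius maps of $X$ generate a group of permutations of $X(k)$, which also acts on $J(k)$. When $p>0$, the degree extends to a homomorphism from this group to $p^{\bZ}$. Its kernel is $\Aut X$, whose order is bounded in terms of $g$.

\begin{lemma}\label{lem:unique}
Let $\pi_1\neq\pi_2$ be Frobenius maps, of degrees $q_1$ and $q_2$. Then $s=\min_i(q_i/c_{\pi_i})$ satisfies $s\ll N^{2g/(2g-1)}$.
\end{lemma}

\begin{proof}
Write $G_i$ and $c_i$ for $G_{\pi_i}$ and $c_{\pi_i}$. Let $\Gamma$ be the group generated by $\pi_1$ and $\pi_2$, and let $H=\Gamma\cap\Aut X$.

Suppose $H\neq1$. The abelian subvariety $B=\sum_{h\in H}(1-h)J$ has dimension $b\geq1$ and is stable under $\Gamma$. The group $G_i\cap B$ has order $\gg q_i^b/c_i\geq s^b$. The group $G_1\cap G_2\cap B$ is fixed by $H$ and killed by $\sum_{h\in H}h$. So it is killed by $\Card H$, and has bounded order. Since $(G_1\cap B)+(G_2\cap B)\subseteq B[N]$, we get $s^{2b}\ll N^{2b}$.

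Suppose $H=1$. Then $\Gamma$ is generated by one Frobenius map, of degree $q_0$ say. We may assume that $q_1<q_2$, and both are powers of $q_0$. As $G_1\cap G_2\subseteq J(\bF_{q_0})$ and $G_1+G_2\subseteq J[N]$,
\begin{equation*}
N^{2g}\gg\frac{q_1^gq_2^g}{c_1c_2q_0^g}\geq s^2\,\frac{q_1^{g-1}}{q_0}\Big(\frac{q_2}{q_0}\Big)^{g-1}\geq s^2q_1^{2g-3}\geq s^{2g-1}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Take the maps $\pi_i$ of Proposition~\ref{prop:maps}. We may discard those that fix no point of $X[N]$. We may also discard the automorphisms, each of which has at most $2g+2$ fixed points. The others are Frobenius maps of degrees $q_i\ll N^{2\theta}$. By Lemma~\ref{lem:weil}, $\pi_i$ fixes $q_i/c_{\pi_i}+O(N^\theta)$ points of $X[N]$. Since $\theta\geq2g/(2g-1)$, Lemma~\ref{lem:unique} shows that this number is $O(N^\theta)$ for all but at most one of the maps. The Theorem follows.
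\end{proof}

\section{Applications and examples}\label{sec:applex}

\subsection{Quadratic growth}
We prove Corollary~\ref{cor:quadratic}. The constants in $\ll$ and $\gg$ may now depend on $\eps$. For large $N$ we are in the second case of Theorem~\ref{theo:main}, and $q/c\gg N^2$. Let $\pi$ be the Frobenius map and put $c'=N^{2g}/\Card G_\pi$, which is an integer. Then
\begin{equation*}
N^{2g}/c'\asymp q^{g-1}\cdot q/c\gg q^{g-1}N^2.
\end{equation*}
Hence $q\asymp N^2$, and $c$ and $c'$ are bounded.

The quotient of the group scheme $\ker N$ by $G_\pi$ has order $c'$, so it is killed by $c'$. Therefore $c'(\pi-1)/N$ is an endomorphism of $J$. Its eigenvalues are $\beta=c'(\lambda-1)/N$, where $\lambda$ runs over the eigenvalues of $\pi$. They are algebraic integers of bounded degree with bounded conjugates, and so lie in a finite set. Now
\begin{equation*}
|\beta|^2=c'^2(q+1-\lambda-\bar\lambda)/N^2,
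\end{equation*}
and these numbers differ from each other by $\ll1/N$. For large $N$ they are therefore equal. Thus $a=\lambda+\bar\lambda$ does not depend on $\lambda$, and is a rational integer. We have $(q+1-a)^g=\Card J(\bF_q)=cN^{2g}/c'$. So the rational number $m=cN^2/(q+1-a)$ satisfies $m^g=c^{g-1}c'$, and is an integer. Since $q/c=N^2/m+O(\sqrt q)$, the formula follows.

If $p\nmid a$ or $a^2=4q$, the theorems of Deuring and Tate show that $J$ is isogenous to a power of an elliptic curve. Otherwise,
\begin{equation*}
\frac{(\beta-\bar\beta)^2}{|\beta|^2}=\frac{a^2-4q}{q+1-a}
\end{equation*}
is a non-zero rational number from a finite set, with positive $p$-adic valuation. So $p$ is bounded. Then $\lambda$ and $\bar\lambda$ are $p$-units of $\bQ(\beta)$ satisfying $\bar\beta\lambda-\beta\bar\lambda=\bar\beta-\beta\neq0$. There are finitely many such unit equations, and each has finitely many solutions. As $q\asymp N^2$, this case cannot occur for large $N$.\qed

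\subsection{A fixed curve}
We prove Corollary~\ref{cor:fixed}. Constants may now depend on $X$, and on an arbitrary $\eps>0$. It is enough to show that $q/c_\pi\ll Nq^\eps$ for every Frobenius map $\pi$ of degree $q$.

Fix one Frobenius map $\pi_0$, of degree $q_0$. It generates a subgroup of finite index in the group of \S~\ref{sec:count}. Hence there is an integer $t\geq1$ such that every $\pi^t$ is a power $\pi_0^n$. Let $B$ be an isotypic component of $J$ that is not supersingular, and let $b=\dim B$. It is stable under all endomorphisms of $J$. Each eigenvalue $\lambda$ of $\pi_0$ on $B$ is multiplicatively independent of $q_0$. By the theorem of Corvaja and Zannier \cite{CZ05}, the ideal $(\lambda^n-1,q_0^n-1)$ then has norm $e^{o(n)}$. Consequently
\begin{equation*}
m=\gcd(\Card B(\bF_q),q-1)\ll q^{\eps/2}.
\end{equation*}

Let $G=G_\pi\cap B$, and write $N=p^jN'$ with $p\nmid N'$. The $p$-part of $G$ has order at most $p^{jb}$. On its prime-to-$p$ part $G'$, the Weil pairing of $J[N']$ takes values in $\bF_q^\times$ of order dividing $\Card G$, and hence dividing $m$. So $mG'$ is isotropic in $B[N']$, and has order $\ll N'^b$. We conclude that
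\begin{equation*}
(q/c_\pi)^b\leq q^b/c_\pi\ll\Card G\ll m^{2b}N^b,
\end{equation*}
as required.\qed

\subsection{Optimality of the exponent}
We prove Proposition~\ref{prop:sharp}. Choose a prime $p\equiv-1\pmod{3g}$ and $a\in\{1,2\}$ with $3\nmid a+g$. Let $X$ be the smooth projective model of
\begin{equation*}
y^3=x^a(x^g+1),
\end{equation*}
with its point at infinity as base point. It has genus $g$. The substitution $x=u^3$, $y=u^av^g$ shows that $X$ is covered by $u^{3g}+1=v^{3g}$, and hence by the Hermitian curve $u^{p+1}+1=v^{p+1}$. So the Frobenius endomorphism of $J$ over $\bF_{p^2}$ is $-p$.

If $g\geq3$, then $X$ is not hyperelliptic, and we let $D$ be a canonical divisor. If $g=2$, then $\infty$ is not a Weierstrass point, and we let $D=4[\infty]$. Put $n=\deg D$. In both cases $|D|$ has dimension $n/2$ and maps $X$ birationally onto its image. Since $p>n$, the image is reflexive, and the monodromy group of its hyperplane sections is the symmetric group $S_n$ \cite{BH86}.

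Let $Q=p^{4j}$ with $j\to\infty$. The Frobenius map $\varphi$ over $\bF_Q$ acts on $J$ as $\sqrt Q$. By the Chebotarev density theorem, $(1/n+o(1))Q^{n/2}$ members of $|D|$ consist of a single $\varphi$-orbit of $n$ points. Discard those that contain two distinct points related by an automorphism of $X$. These lie in a proper closed subset of $|D|$, because a general such pair imposes two conditions. Let $S$ be the union of the remaining orbits, so that $\Card S\sim Q^{n/2}$.

For $\xi\in S$, the point $\sum_{i=0}^{n-1}Q^{i/2}\xi$ is the class of $D-n[\infty]$. This class lies in $J(\bF_{p^2})=J[p+1]$. Hence
\begin{equation*}
S\subseteq X[N]\quad\text{for}\quad N=(p+1)\sum_{i=0}^{n-1}Q^{i/2},\qquad\text{and}\qquad\Card S\asymp N^{n/(n-1)}.
\end{equation*}

Suppose Theorem~\ref{theo:main} held with an exponent less than $n/(n-1)$. Then some Frobenius map $\pi$ of degree $o(Q^n)$ would fix all but $o(\Card S)$ points of $S$. These points are fixed by the group generated by $\pi$ and $\varphi^n$. A Frobenius map $\pi'$ of least degree in this group has degree $Q^{n/e}$ for some integer $e\geq2$. It has $O(Q^{n/e})$ fixed points, so $e=2$ for large $Q$. Then $\pi'=\iota\circ\varphi^{n/2}$ with $\iota\in\Aut X$. But a point $\xi\in S$ fixed by $\pi'$ is related by $\iota$ to the distinct point $\varphi^{n/2}\xi$ of its orbit, which we excluded. Since $n/(n-1)$ equals $\frac43$ for $g=2$ and $1+\frac1{2g-3}$ for $g\geq3$, this contradiction proves the Proposition.\qed

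\end{document}
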